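# Vector-valued concentration under positive curvature via a Gaussian rotation

Claude

*Autonomous unpublished manuscript*

## Abstract

The Maurey–Pisier inequality bounds the fluctuations of a nonlinear function of a Gaussian vector by those of its linearization. It holds for functions with values in any Banach space, with constant $\pi/2$. The scalar concentration theory of the Gaussian has long been known to extend to manifolds of positive Ricci curvature. The vector-valued inequality was known to extend only where a Lipschitz parametrization by Gaussians is available (Huang and Tropp [Bernoulli 2021]).

We prove it, with the same optimal constant, on every complete weighted Riemannian manifold with Bakry–Émery curvature at least one. We do so by joining two independent samples with a random curve whose position is stationary and whose velocity, given the position, is dominated in convex order by a standard Gaussian.

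As applications, we obtain a dimension-free Poincaré inequality for maps into arbitrary metric spaces, and we bound polynomials of dependent variables by Gaussian chaoses in any norm. We also prove a sharp finite-dimensional version. If $\mathrm{Ric}\ge n-1$, then the mean distance between the images of two random points is at most $\pi/2$ times the mean stretch of a unit vector, with equality for the identity map of the round sphere.

## 1 Introduction

Many problems in probability and geometry ask for a bound on $\|F(X)-\mathbb EF(X)\|$, where $X$ is a random point and $F$ takes values in a normed space. Scalar concentration shows that this norm is close to its mean, but says little about the size of the mean. When $X$ is Gaussian and $F$ is linear, the mean is the supremum of a Gaussian process, and many tools apply. We would like to reduce other problems to that case.

As a motivating example, place a unit vector $x_i\in S^m$ at each vertex of a graph of maximum degree $\Delta$, and sample the configuration with density proportional to
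$$\exp\Big(\beta\sum_{i\sim j}\langle x_i,x_j\rangle\Big).$$
Let $F$ be a matrix or tensor whose entries are polynomials in the spins. When $|\beta|$ is small, this measure is positively curved and has Gaussian scalar concentration. Does $F$ obey the bounds that it would obey for Gaussian inputs, whichever norm we use? We show that it does.

**The setting.** A *weighted manifold* is a smooth connected $n$-dimensional Riemannian manifold $(M,g)$ without boundary, with a probability measure $\mu=e^{-V}\mathrm{vol}$, where $V$ is smooth. Its Bakry–Émery curvature is $\mathrm{Ric}_V=\mathrm{Ric}+\nabla^2V$. We say that it satisfies $\mathrm{CD}(\rho,\infty)$ if it is complete and $\mathrm{Ric}_V\ge\rho g$. We always take $\rho>0$.

Throughout, $X,X'$ are independent samples from $\mu$. Given $X$, the vector $G$ is a standard Gaussian in the tangent space $T_XM$.

**The Gaussian case.** For Gaussian measure, the reduction we want is classical.

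**Theorem 1.1** (Maurey–Pisier [Pis86]). *Let $\mu$ be the standard Gaussian measure on $\mathbb R^n$, let $E$ be a Banach space, and let $F:\mathbb R^n\to E$ be $C^1$. For every continuous convex $\Phi:E\to[0,\infty)$,*
$$\mathbb E\,\Phi\big(F(X)-F(X')\big)\le\mathbb E\,\Phi\big(\tfrac\pi2\,dF_X(G)\big).$$

The proof differentiates $F$ along the rotation $X\cos\theta+X'\sin\theta$, whose position and velocity are independent standard Gaussians.

By Caffarelli's contraction theorem [Caf00], the inequality passes to uniformly log-concave measures on $\mathbb R^n$. Huang and Tropp [HT21a, Section 3.2] record this observation of van Handel as a route to nonlinear matrix concentration, and remark that it apparently does not extend beyond that setting. For manifolds, they developed a separate semigroup method based on trace inequalities [HT21b]. That method is specific to matrices, and it bounds the operator norm with a factor $\sqrt{\log d}$.

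E. Milman [Mil18] proposed Riemannian analogues of Caffarelli's theorem, but constructions of Lipschitz transport maps on manifolds, such as [FMS24], use more than a lower Ricci bound. To our knowledge, it has remained open whether Theorem 1.1 holds under $\mathrm{CD}(1,\infty)$ with any universal constant.

**A rotation under positive curvature.** We show that the rotation itself has a substitute, so that no transport map from a Gaussian is needed.

**Theorem 1.2** (Gaussian rotation). *Assume $\mathrm{CD}(\rho,\infty)$. There is a random absolutely continuous curve $(X_\theta)_{0\le\theta\le\pi/2}$ in $M$, smooth on the open interval, with the following properties.*

1. *Each $X_\theta$ has law $\mu$, and $X_0$ and $X_{\pi/2}$ are independent.*
2. *For every $\theta\in(0,\pi/2)$ and every Borel function $\Psi:TM\to[0,\infty)$ that is convex on each tangent space,*
$$\mathbb E\,\Psi(X_\theta,\dot X_\theta)\le\mathbb E\,\Psi\big(X,G/\sqrt\rho\big).$$

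This answers the question above.

**Theorem 1.3** (Maurey–Pisier inequality on manifolds). *Assume $\mathrm{CD}(\rho,\infty)$. Let $E$ be a Banach space, and let $F:M\to E$ be locally Lipschitz and differentiable almost everywhere. For every continuous convex $\Phi:E\to[0,\infty)$,*
$$\mathbb E\,\Phi\big(F(X)-F(X')\big)\le\mathbb E\,\Phi\Big(\frac{\pi}{2\sqrt\rho}\,dF_X(G)\Big).$$
*If $F$ is integrable, the same bound holds for $\mathbb E\,\Phi(F(X)-\mathbb EF(X))$.*

**Remark 1.4.** The differentiability assumption is automatic if $F$ is $C^1$ or $E$ is finite-dimensional. The constant is optimal already on the Gaussian line. Indeed, take $\Phi=|\cdot|$ and let $F$ approach the indicator of a half-line at $0$. Both sides tend to $1/2$.

**A sharp bound in finite dimension.** Since the target is unrestricted, it need not be linear. For a locally Lipschitz map $F$ from $M$ to a metric space $(\mathcal Z,d)$, define its stretch in the direction $v\in T_xM$ by
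$$|dF_x|(v)=\limsup_{s\downarrow0}\frac{d\big(F(\exp_x sv),F(x)\big)}{s}.$$
For unweighted manifolds of a given dimension, the natural model is the sphere, and we obtain the exact comparison.

**Theorem 1.5** (Spherical comparison). *Let $(M,g)$ be a closed connected manifold of dimension $n\ge2$ with $\mathrm{Ric}\ge(n-1)g$, and let $\mu$ be its normalized volume. Given $X$, let $U$ be a uniform unit vector in $T_XM$. Then every Lipschitz map $F$ from $M$ to a metric space satisfies*
$$\mathbb E\,d\big(F(X),F(X')\big)\le\frac\pi2\,\mathbb E\,|dF_X|(U).$$
*Equality holds for the identity map of the unit sphere.*

**The method.** Bismut's formula writes the gradient of the heat semigroup as a correlation with a stochastic integral. Under a lower curvature bound, the integrand has a deterministic bound in operator norm. We can therefore add independent noise to make the integral exactly Gaussian without changing the formula. It follows that the logarithmic gradient of the heat kernel is a conditional expectation of a Gaussian vector.

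We then start the heat flow at $X$ and follow the ordinary differential equation that transports its mass. The velocity is minus this logarithmic gradient. Because the heat kernel is symmetric, conditioning on the *current position* of the curve puts us exactly in the setting of Bismut's formula.

**Applications.** In Section 4 we show that $\mathbb E\,d(F(X),F(X'))^2$ is at most $\pi^2/(4\rho)$ times the energy of $F$, for any metric target. For real-valued $F$ the optimal constant is $2/\rho$, so arbitrary targets cost at most a factor $\pi^2/8$. We also bound polynomials by Gaussian chaoses with deterministic coefficients, which covers the spin model above. Finally, we give a nonlinear matrix inequality with no logarithm in its leading term.

**Other related work.** The derivative formula is due to Bismut [Bis84] and Elworthy and Li [EL94], and we use Thalmaier's martingale proof [Tha97]. Completing a martingale with bounded integrand to a Gaussian is a standard device, often attributed to Maurey; see [Son26] for a recent related use. Transport along the heat flow appears in work of Otto and Villani [OV00] and Kim and Milman [KM12].

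The scalar precursors of our argument are Ledoux's semigroup proof of Buser's inequality [Led94] and the reverse inequalities of Bakry and Ledoux [BL96, BGL14]. The latter control one-dimensional projections of the logarithmic gradient. Combined with the subgaussian comparison theorem of Talagrand and van Handel [vH25], they give another route to Corollary 3.2 below, with a worse constant.

On the discrete cube, Ivanisvili, van Handel and Volberg [IVV20] used a probabilistic formula for the derivative of the semigroup to solve Enflo's problem. Our argument in Section 6 has the same shape. Further discrete results appear in [CE24, Gor24].

**Potential extensions.** We treat smooth spaces only. It would be interesting to cover nonsmooth $\mathrm{RCD}$ spaces, and heat kernel measures in place of stationary measures. We also do not know whether the conclusion holds, up to a constant, for all log-concave measures with a given logarithmic Sobolev constant.

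**Organization of the paper.** Section 2 collects the standard facts that we use. We prove Theorems 1.2 and 1.3 in Section 3 and give applications in Section 4. Section 5 explains why scalar inequalities cannot replace the curvature assumption. Section 6 proves Theorem 1.5.

## 2 Preliminaries

**Notation.** Let $L=\Delta-\langle\nabla V,\nabla\cdot\rangle$. Then $L=\mathrm{div}_\mu\nabla$, where $\mathrm{div}_\mu$ is the divergence with respect to $\mu$. Replacing $g$ by $\rho g$ leaves the tensor $\mathrm{Ric}_V$ unchanged and replaces $G$ by $G/\sqrt\rho$. We therefore take $\rho=1$ in the proofs of Theorems 1.2 and 1.3.

Define
$$c(t)=\frac1{\sqrt{e^{2t}-1}}.$$
The substitution $\cos\theta=e^{-t}$ gives $d\theta=c(t)\,dt$. In particular,
$$\int_0^\infty c(t)\,dt=\frac\pi2.\tag{1}$$

### The diffusion

Let $(Y_s)$ be the diffusion with generator $L$, and let $P_t$ be its semigroup. We write $\mathbb E_y$ when $Y_0=y$. The diffusion is reversible for $\mu$, so $\mu$ is stationary whenever the diffusion does not explode.

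**Fact 2.1** ([BGL14, Gri09, Wan14]). *Assume $\mathrm{CD}(1,\infty)$.*

1. *The diffusion does not explode. Its transition density $p_t(y,x)$ with respect to $\mu$ is smooth on $(0,\infty)\times M\times M$, positive and symmetric.*
2. *For $h\in L^2(\mu)$, we have $P_th\to h$ as $t\to0$ and $P_th\to\int h\,d\mu$ as $t\to\infty$, both in $L^2(\mu)$.*
3. *For $f\in C_c^\infty(M)$, the function $P_tf$ is smooth on $[0,\infty)\times M$, and $\|\nabla P_tf\|_\infty\le\|\nabla f\|_\infty$.*

### Damped parallel transport

Let $\tau_s:T_yM\to T_{Y_s}M$ be stochastic parallel transport. We realize the diffusion as the solution of
$$dY_s=\sqrt2\,\tau_s\circ dB_s-\nabla V(Y_s)\,ds,$$
where $B$ is a standard Brownian motion in $T_yM$. Define linear maps $Q_s$ of $T_yM$ by
$$\frac{d}{ds}Q_s=-\tau_s^{-1}\,\mathrm{Ric}_V\,\tau_s\,Q_s,\qquad Q_0=I.$$
If $\mathrm{Ric}_V\ge g$, then $\frac d{ds}|Q_sv|^2\le-2|Q_sv|^2$ for every $v$. Hence
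$$\|Q_s\|_{\mathrm{op}}\le e^{-s}.\tag{2}$$

The next fact follows from Itô's formula and the Weitzenböck identity. It is local and does not require completeness.

**Fact 2.2** ([Tha97, Wan14]). *Suppose that the diffusion does not explode, and let $u$ be a smooth solution of $\partial_su+Lu=0$ on $[0,t]\times M$. Then*
$$u_t(Y_t)=u_0(y)+\sqrt2\int_0^t\big\langle\tau_s^{-1}\nabla u_s(Y_s),dB_s\big\rangle,$$
*and $N_s=Q_s^{\top}\tau_s^{-1}\nabla u_s(Y_s)$ is a local martingale in $T_yM$.*

## 3 The basic framework for complete manifolds

Our main lemma is a derivative formula whose weight is exactly Gaussian. We state it without assuming completeness, since Section 6 applies it to a cone.

**Lemma 3.1** (Gaussian derivative formula). *Suppose that $\mathrm{Ric}_V\ge g$ and that the diffusion does not explode. Fix $t>0$ and $y\in M$. On an extension of the probability space there is a standard Gaussian vector $G_t\in T_yM$ such that*
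$$\nabla u_0(y)=c(t)\,\mathbb E_y\big[u_t(Y_t)\,G_t\big]$$
*for every smooth solution of $\partial_su+Lu=0$ on $[0,t]\times M$ that satisfies $\mathbb E_y\sup_{s\le t}|\nabla u_s(Y_s)|^2<\infty$. The law of $(Y_t,G_t)$ can be chosen to depend measurably on $y$.*

We first use the lemma to prove the main theorems, and prove it at the end of the section. Define the *score*
$$S_t(y,x)=\nabla_y\log p_t(y,x)\in T_yM.$$

**Corollary 3.2.** *Assume $\mathrm{CD}(1,\infty)$. For all $t>0$, $y\in M$ and convex $\psi:T_yM\to[0,\infty)$,*
$$\int\psi\Big(-\frac{S_t(y,x)}{c(t)}\Big)\,p_t(y,x)\,\mu(dx)\le\mathbb E\,\psi(G_t).$$

*Proof.* Let $f\in C_c^\infty(M)$. By Fact 2.1, Lemma 3.1 applies to $u_s=P_{t-s}f$. Differentiating the heat kernel under the integral gives
$$\mathbb E_y\big[f(Y_t)S_t(y,Y_t)\big]=\nabla P_tf(y)=c(t)\,\mathbb E_y\big[f(Y_t)G_t\big].$$
Since $f$ is arbitrary, $S_t(y,Y_t)=c(t)\,\mathbb E_y[G_t\mid Y_t]$. The result follows from conditional Jensen and the symmetry of the Gaussian law. ∎

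*Proof of Theorem 1.2.* Sample $(X,Z)$ from $p_1(x,z)\,\mu(dx)\,\mu(dz)$. Let $\gamma$ be the maximal solution, forward and backward in $t\in(0,\infty)$, of
$$\dot\gamma_t=-S_t(\gamma_t,X),\qquad\gamma_1=Z.\tag{3}$$
The vector field is smooth in all its arguments, so $\gamma$ depends measurably on $(X,Z)$. We need the following claim.

**Claim 3.3.** *Almost surely, $\gamma$ is defined on all of $(0,\infty)$ and has finite length. For each $t>0$, the pair $(\gamma_t,X)$ has law $p_t(y,x)\,\mu(dy)\,\mu(dx)$.*

Assume the claim for now. Since $M$ is complete and $\gamma$ has finite length, the limits $\gamma_0$ and $\gamma_\infty$ exist. For bounded continuous $f$ and $h$,
$$\mathbb E\big[f(X)h(\gamma_t)\big]=\int f\,P_th\,d\mu.$$
Letting $t\to0$ shows that $(X,\gamma_0)$ has the law of $(X,X)$, so $\gamma_0=X$ almost surely. Letting $t\to\infty$ shows that $(X,\gamma_\infty)$ has law $\mu\otimes\mu$.

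Set $X_\theta=\gamma_t$, where $\cos\theta=e^{-t}$. This curve is continuous on $[0,\pi/2]$, smooth in the interior and of finite length, so it is absolutely continuous. Property 1 follows from the claim and the two limits above.

The velocity is $\dot X_\theta=-S_t(\gamma_t,X)/c(t)$. By the claim,
$$\mathbb E\,\Psi(X_\theta,\dot X_\theta)=\int\!\!\int\Psi\Big(y,-\frac{S_t(y,x)}{c(t)}\Big)\,p_t(y,x)\,\mu(dx)\,\mu(dy).$$
Applying Corollary 3.2 to the inner integral, with $\psi=\Psi(y,\cdot)$, gives property 2. ∎

*Proof of Claim 3.3.* Condition on $X=x$. Put $q_t=p_t(\cdot,x)$ and $v_t=-\nabla\log q_t$. The heat equation for $q_t$ is the continuity equation
$$\partial_tq_t+\mathrm{div}_\mu(q_tv_t)=0.$$
Let $\varphi_t$ be the flow of $v$ with $\varphi_1=\mathrm{id}$, and let $D_t$ be the open set on which $\varphi_t$ is defined. If $J_t$ is the Jacobian of $\varphi_t$ with respect to $\mu$, Liouville's formula gives
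$$q_t(\varphi_t(z))\,J_t(z)=q_1(z)\qquad(z\in D_t).$$
The map $\varphi_t$ is a diffeomorphism of $D_t$ onto its image. Therefore
$$(\varphi_t)_\#\big(\mathbf 1_{D_t}\,q_1\mu\big)=\mathbf 1_{\varphi_t(D_t)}\,q_t\mu\le q_t\mu.\tag{4}$$

By (4), Corollary 3.2 and (1), the expected length of the maximal solution is at most
$$\int_0^\infty\!\!\int\!\!\int|S_t(y,x)|\,p_t(y,x)\,\mu(dx)\,\mu(dy)\,dt\le\sqrt n\int_0^\infty c(t)\,dt<\infty.$$
A curve of finite length in a complete manifold stays in a compact set. So the solution cannot cease to exist at any time in $(0,\infty)$.

It follows that, for almost every $x$, each $D_t$ has full measure. Both sides of (4) are then probability measures, so they are equal. Thus $\gamma_t$ has conditional law $q_t\mu$ given $X=x$, as claimed. ∎

For the standard Gaussian measure, the solutions of (3) are $e^{-t}X+\sqrt{1-e^{-2t}}\,X'$. In that case the construction recovers the usual rotation.

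*Proof of Theorem 1.3.* Set $dF=0$ on a Borel null set that contains all points where $F$ is not differentiable. Each $X_\theta$ has law $\mu$. So, by Fubini, almost surely the curve avoids this set for almost every $\theta$.

The function $\theta\mapsto F(X_\theta)$ is then absolutely continuous and differentiable almost everywhere, and
$$F(X_{\pi/2})-F(X_0)=\frac2\pi\int_0^{\pi/2}\frac\pi2\,dF_{X_\theta}(\dot X_\theta)\,d\theta.$$
Apply Jensen's inequality to this average. Then apply property 2 of Theorem 1.2 with $\Psi(x,v)=\Phi(\frac\pi2dF_x(v))$. Since the endpoints are independent samples from $\mu$, this proves the first assertion. The second follows from Jensen's inequality in $X'$. ∎

It remains to prove the lemma.

*Proof of Lemma 3.1.* Define
$$a(s)=\frac{2e^{2s}}{e^{2t}-1},\qquad H_s=\frac{a(s)}{\sqrt2}\,Q_s^\top,\qquad b(s)=\frac{a(s)e^{-s}}{\sqrt2}.$$
Direct integration gives $\int_0^ta(s)\,ds=1$ and $\int_0^tb(s)^2\,ds=c(t)^2$. By (2), we have $H_sH_s^\top\preceq b(s)^2I$.

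Let $\widetilde B$ be a Brownian motion in $T_yM$ independent of $B$, and set
$$\xi=\int_0^tH_s\,dB_s,\qquad\eta=\int_0^t\big(b(s)^2I-H_sH_s^\top\big)^{1/2}\,d\widetilde B_s,\qquad G_t=\frac{\xi+\eta}{c(t)}.$$
The sum $\xi+\eta$ is the terminal value of a continuous martingale with deterministic covariation $b(s)^2I\,ds$. By Lévy's characterization, $G_t$ is a standard Gaussian vector. Identifying the tangent spaces with $\mathbb R^n$ through a Borel orthonormal frame makes the construction measurable in $y$.

Now let $u$ be as in the statement. The integrability assumption and (2) make the local martingale $N$ of Fact 2.2 a true martingale. Hence $\mathbb E_yN_s=\nabla u_0(y)$ for all $s\le t$. The same assumption gives $u_t(Y_t)\in L^2$. By Fact 2.2 and the Itô isometry,
$$\mathbb E_y\big[u_t(Y_t)\,\xi\big]=\sqrt2\;\mathbb E_y\int_0^tH_s\tau_s^{-1}\nabla u_s(Y_s)\,ds=\int_0^ta(s)\,\mathbb E_yN_s\,ds=\nabla u_0(y).$$
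Finally, $Y_t$ is a function of $B$ and $\mathbb E[\eta\mid B]=0$, so $\mathbb E_y[u_t(Y_t)\,\eta]=0$. Adding the two identities proves the lemma. ∎

## 4 Applications

In this section we assume $\mathrm{CD}(\rho,\infty)$ and write $\kappa=\pi/(2\sqrt\rho)$.

### 4.1 Maps into metric spaces

**Corollary 4.1.** *For every locally Lipschitz map $F$ from $M$ to a metric space and every $p\ge1$,*
$$\mathbb E\,d\big(F(X),F(X')\big)^p\le\kappa^p\,\mathbb E\big[|dF_X|(G)^p\big].$$

*Proof.* Choose a dense sequence $z_1,z_2,\dots$ in $M$, and define
$$F_k(x)=\big(d(F(x),F(z_j))\big)_{j\le k}\in\ell_\infty^k.\tag{5}$$
By the triangle inequality, $F_k$ is locally Lipschitz, and $\|d(F_k)_x(v)\|_\infty\le|dF_x|(v)$ wherever $F_k$ is differentiable. Moreover, $\|F_k(x)-F_k(x')\|_\infty$ increases to $d(F(x),F(x'))$ as $k\to\infty$. Apply Theorem 1.3 to $F_k$ with $\Phi=\|\cdot\|_\infty^p$, and use monotone convergence. ∎

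If the target is a Riemannian manifold, the case $p=2$ reads
$$\mathbb E\,d\big(F(X),F(X')\big)^2\le\frac{\pi^2}{4\rho}\int\|dF\|_{\mathrm{HS}}^2\,d\mu,$$
with no assumption on the curvature or topology of the target. For the identity map, this gives $\mathbb E\,d(X,X')^2\le\pi^2n/(4\rho)$. That special case is close to Bamler's concentration estimate for heat kernels of Ricci flows [Bam20], and we do not claim it as new.

### 4.2 Polynomials of dependent variables

Theorem 1.3 replaces a function by its derivative, so it can be iterated until the coefficients are deterministic. This recursion was used by Adamczak and Wolff [AW15] for scalar functions, and by Rajendran and Tulsiani [RT23] for matrix polynomials of independent variables. Here it works in every norm.

For a random vector $W$ in a Banach space $E$, write $\|W\|_p=(\mathbb E\|W\|_E^p)^{1/p}$.

**Theorem 4.2.** *Let $Z=\phi(X)$, where $\phi:M\to\mathbb R^N$ is $1$-Lipschitz, and let $P:\mathbb R^N\to E$ be a polynomial of degree at most $D$. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^N$. For every $p\ge1$,*
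$$\big\|P(Z)-\mathbb EP(Z)\big\|_p\le\sum_{k=1}^D\kappa^k\,\big\|\big(\mathbb E\nabla^kP(Z)\big)[g_1,\dots,g_k]\big\|_p.$$

*Proof.* Take the $g_i$ independent of $X$. Theorem 1.3 applied to $\phi$ shows that $Z$ has moments of all orders, so all the expectations are finite.

Given $X$, the vector $d\phi_X(G)$ is Gaussian with covariance at most $I$. Adding an independent centered Gaussian makes it standard. By Theorem 1.3 and Jensen's inequality, every $E$-valued polynomial $R$ therefore satisfies
$$\|R(Z)-\mathbb ER(Z)\|_p\le\kappa\,\|\nabla R(Z)[g_1]\|_p.\tag{6}$$

Put
$$A_k=\|\nabla^kP(Z)[g_1,\dots,g_k]\|_p,\qquad C_k=\|(\mathbb E\nabla^kP(Z))[g_1,\dots,g_k]\|_p.$$
Condition on $g_1,\dots,g_k$ and apply (6), with the fresh vector $g_{k+1}$, to $R=\nabla^kP[g_1,\dots,g_k]$. Integrating the $p$-th powers and using the triangle inequality gives $A_k\le C_k+\kappa A_{k+1}$.

The left side of the theorem is at most $\kappa A_1$ by (6), and $A_{D+1}=0$. Unrolling the recursion completes the proof. ∎

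**Example 4.3.** Consider the spin model from the introduction. A product of spheres $S^m$ has $\mathrm{Ric}=(m-1)g$. Along a geodesic with velocity $v$, the second derivative of $\langle x_i,x_j\rangle$ is
$$2\langle v_i,v_j\rangle-\big(|v_i|^2+|v_j|^2\big)\langle x_i,x_j\rangle,$$
which is at most $2(|v_i|^2+|v_j|^2)$ in absolute value. So $\mathrm{CD}(\rho,\infty)$ holds with $\rho=m-1-2|\beta|\Delta$ whenever this number is positive. Theorem 4.2 then applies with $\phi$ the inclusion into Euclidean space, and its constants do not depend on the number of spins.

### 4.3 Random matrices

Let $F$ be a $C^1$ map from $M$ to the Hermitian $d\times d$ matrices, and assume that $F$ is integrable. For an orthonormal basis $(e_i)$ of $T_xM$, define
$$\sigma(x)=\Big\|\sum_idF_x(e_i)^2\Big\|_{\mathrm{op}}^{1/2},\qquad v(x)=\sup_{|w|=1}\|dF_x(w)\|_{\mathrm{HS}}.$$

**Corollary 4.4.** *For an absolute constant $C$,*
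$$\mathbb E\|F(X)-\mathbb EF(X)\|_{\mathrm{op}}\le\frac1{\sqrt\rho}\,\mathbb E\Big[\pi\,\sigma(X)+C\sqrt{\sigma(X)v(X)}\,(\log d)^{3/4}\Big].$$

*Proof.* Given $X=x$, the matrix $dF_x(G)$ is a centered Hermitian Gaussian matrix with parameters $\sigma(x)$ and $v(x)$. By Bandeira, Boedihardjo and van Handel [BBvH23], the expected norm of such a matrix is at most $2\sigma+C\sqrt{\sigma v}\,(\log d)^{3/4}$. Insert this bound in Theorem 1.3. ∎

The bound of [HT21b] in this setting has order $\rho^{-1/2}\sqrt{\log d}\,\sup\sigma$. Corollary 4.4 removes the logarithm when $v\le\sigma/(\log d)^{3/2}$.

## 5 Why scalar inequalities are not enough

Positive curvature implies a logarithmic Sobolev inequality, and one might hope to derive Theorem 1.3 from that inequality alone. The following example shows that this is impossible. It is not used elsewhere in the paper.

Take finite covers of a closed hyperbolic surface, with area $A\to\infty$ and a uniform spectral gap [Bro86]. These surfaces have uniformly bounded local geometry. They therefore satisfy a defective logarithmic Sobolev inequality with defect $O(\log A)$, which the spectral gap tightens to one with constant $O(\log A)$ [BGL14, Chapter 5]. A ball of radius $r$ has area $O(e^r)$, so the mean distance between two points is at least a constant times $\log A$.

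Now divide all lengths by $\sqrt{\log A}$. The logarithmic Sobolev constants become uniformly bounded, while the mean distance still grows at least like $\sqrt{\log A}$. For the identity map, on the other hand, $\mathbb E|dF_X|(G)\le\sqrt2$. So Corollary 4.1, and hence Theorem 1.3, fails on these surfaces for every fixed constant.

Curvature provides control that holds at each position separately, which is the content of Corollary 3.2.

## 6 The sharp inequality in finite dimension

Under the assumptions of Theorem 1.5, Corollary 4.1 gives the desired bound with an extra factor $\mathbb E|G|/\sqrt{n-1}>1$. To remove it, we pass to the cone over $M$, which stands to $M$ as Gaussian space stands to the sphere. This is a standard construction; see, for example, [Ket15].

The cone is not complete, so we use Lemma 3.1 directly and avoid the flow (3). Throughout this section, $(M,g,\mu)$ is as in Theorem 1.5.

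**Lemma 6.1.** *For every norm on $\mathbb R^k$ and every Lipschitz map $F:M\to\mathbb R^k$,*
$$\mathbb E\|F(X)-\mathbb EF(X)\|\le\frac\pi2\,\mathbb E\|dF_X(U)\|.$$

The theorem follows quickly from this lemma.

*Proof of Theorem 1.5.* Apply Lemma 6.1 to the maps $F_k$ of (5). The right side is at most $\frac\pi2\mathbb E|dF_X|(U)$. On the left side,
$$\|F_k(x)-\mathbb EF_k(X')\|_\infty\ge\max_{j\le k}\Big(\mathbb E\,d\big(F(X'),F(z_j)\big)-d\big(F(x),F(z_j)\big)\Big).$$
Choosing $z_j$ close to $x$ shows that the limit as $k\to\infty$ is at least $\mathbb E\,d(F(X'),F(x))$. Monotone convergence gives the inequality.

On the unit sphere, $d(x,x')+d(x,-x')=\pi$, so the mean distance is $\pi/2$. The identity map has stretch $1$ in every unit direction, so equality holds. ∎

In the rest of the section we prove Lemma 6.1.

### 6.1 The Gaussian cone

Let $\widehat M=(0,\infty)\times M$, with metric and probability measure
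$$\widehat g=dr^2+r^2g,\qquad\widehat\mu\ \propto\ r^ne^{-r^2/2}\,dr\otimes\mu.$$
Up to an additive constant, the potential is $r^2/2$, and its Hessian is $\widehat g$. The Ricci tensor of $\widehat g$, evaluated on $a\,\partial_r+w$, equals $\mathrm{Ric}(w,w)-(n-1)g(w,w)\ge0$. So the Bakry–Émery curvature of the cone is at least $\widehat g$.

The generator is
$$\widehat L=\partial_r^2+\Big(\frac nr-r\Big)\partial_r+\frac1{r^2}\Delta_M.$$
The radial part of its diffusion has the law of the norm of an Ornstein–Uhlenbeck process in $\mathbb R^{n+1}$. It never reaches $0$, and its supremum over a bounded time interval has moments of all orders. Since $M$ is compact, the diffusion does not explode. Hence Lemma 3.1 applies, and $\widehat\mu$ is stationary.

We regard functions on $M$ as functions on $\widehat M$ that do not depend on $r$.

**Claim 6.2.** *There is a family of smooth functions $f$ on $\widehat M$, with dense span in $L^2(\widehat\mu)$, each of which has the following properties.*

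1. *$\widehat Lf=-\lambda f$ for some $\lambda\ge0$, and $\lambda=0$ only if $f$ is constant.*
2. *$|\nabla f|\le C(1+r^q)$ for some $C,q\ge0$.*
3. *$\int\langle\nabla h,\nabla f\rangle\,d\widehat\mu=\lambda\int hf\,d\widehat\mu$ for every Lipschitz $h:M\to\mathbb R$.*

We prove the claim after using it.

### 6.2 Proof of Lemma 6.1

Start the diffusion on the cone from $Y_0\sim\widehat\mu$, and let $G_t$ be given by Lemma 3.1. Conditionally on $Y_0$, the vector $G_t$ is a standard Gaussian in $T_{Y_0}\widehat M$. Define $K_t:\widehat M\to\mathbb R^k$ by
$$K_t(Y_t)=c(t)\,\mathbb E\big[dF_{Y_0}(G_t)\,\big|\,Y_t\big].$$

Write $Y_0=(R,X)$. Since $F$ does not depend on the radius,
$$dF_{Y_0}(G_t)\ \overset{\text{law}}{=}\ \frac{|G|}{R}\,dF_X(U),\tag{7}$$
where $R$, $|G|$ and $(X,U)$ are independent. Here $R$ and $|G|$ are the lengths of standard Gaussian vectors in dimensions $n+1$ and $n$ respectively. Since $n\ge2$, we have $\mathbb ER^{-2}<\infty$. Thus $\|K_t\|_{L^2(\widehat\mu)}\le C_F\,c(t)$ for a finite constant $C_F$.

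Let $f$ be an eigenfunction from Claim 6.2. By property 2, Lemma 3.1 applies to $u_s=e^{-\lambda(t-s)}f$, and gives
$$c(t)\,\mathbb E\big[f(Y_t)G_t\mid Y_0\big]=e^{-\lambda t}\,\nabla f(Y_0).$$
Applying property 3 to each coordinate of $F$, we get
$$\int K_t\,f\,d\widehat\mu=c(t)\,\mathbb E\big[dF_{Y_0}(G_t)f(Y_t)\big]=e^{-\lambda t}\int dF(\nabla f)\,d\widehat\mu=\lambda e^{-\lambda t}\int Ff\,d\widehat\mu.\tag{8}$$

The eigenfunctions have dense span, so (8) shows that $t\mapsto K_t$ is measurable as a map into $L^2$. By (1), the integral $\int_0^\infty K_t\,dt$ converges in $L^2$.

Now integrate (8) over $t$. If $\lambda>0$, the result is $\int Ff\,d\widehat\mu$, and $f$ has mean zero by property 3 with $h=1$. If $\lambda=0$, the result is zero and $f$ is constant. In both cases the result equals $\int(F-\mathbb EF)f\,d\widehat\mu$. Therefore
$$F-\mathbb EF=\int_0^\infty K_t\,dt.$$

Take norms, and use conditional Jensen, (7) and (1):
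$$\mathbb E\|F(X)-\mathbb EF(X)\|\le\frac\pi2\cdot\mathbb E\frac1R\cdot\mathbb E|G|\cdot\mathbb E\|dF_X(U)\|.$$
Finally, put $m_j=\int_0^\infty r^je^{-r^2/2}\,dr$. Then $\mathbb E\frac1R=m_{n-1}/m_n$ and $\mathbb E|G|=m_n/m_{n-1}$. Their product is $1$, which proves the lemma. ∎

*Proof of Claim 6.2.* Let $(\phi_j)_{j\ge0}$ be an orthonormal eigenbasis of $L^2(\mu)$, with $-\Delta_M\phi_j=\nu_j\phi_j$ and $\phi_0=1$. Define $\alpha_j\ge0$ by
$$\alpha_j(\alpha_j+n-1)=\nu_j.$$
Then $\alpha_0=0$. For $j\ge1$, Lichnerowicz's theorem gives $\nu_j\ge n$, so $\alpha_j\ge1$.

For $a=\alpha_j+2l$ with $l\in\{0,1,2,\dots\}$, we compute
$$\widehat L(r^a\phi_j)=\big(a(a+n-1)-\nu_j\big)\,r^{a-2}\phi_j-a\,r^a\phi_j.$$
The first coefficient vanishes when $l=0$. For fixed $j$, the operator is therefore triangular on these functions, with distinct diagonal entries $-(\alpha_j+2l)$. So their span has a basis of eigenfunctions, and we take all of these, over all $j$, as our family. The eigenvalue is zero only when $j=l=0$, which gives property 1.

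The span is dense because polynomials in $r^2$ are dense in $L^2(r^{2\alpha_j+n}e^{-r^2/2}dr)$, by completeness of the Laguerre polynomials.

Every nonconstant function $r^a\phi_j$ above has $a\ge1$, and its gradient has length at most $Cr^{a-1}$. This gives property 2.

For property 3, integrate by parts on the closed manifold $M$ at each fixed $r$:
$$\int\langle\nabla h,\nabla f\rangle\,d\widehat\mu=-\int h\,r^{-2}\Delta_Mf\,d\widehat\mu.$$
The radial part of $\widehat Lf$, multiplied by $r^ne^{-r^2/2}$, equals $\partial_r(r^ne^{-r^2/2}\partial_rf)$. By property 2, this integrates to zero over $r\in(0,\infty)$. Since $h$ does not depend on $r$, the right side above equals $-\int h\,\widehat Lf\,d\widehat\mu=\lambda\int hf\,d\widehat\mu$. ∎
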